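\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PE}{\widetilde{\mathbf{E}}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Amax}{\mathcal{A}_{\max}}
\newcommand{\SoS}{\mathsf{SoS}}
\newcommand{\sosn}[1]{\left\|#1\right\|_{\mathrm{sos}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\EU}{\mathsf{E}_U}
\DeclareMathOperator{\Tr}{Tr}
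\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\supp}{supp}

\title{\bf The Sum-of-Squares Trade-off for\\ Maxima of Random Tensors on the Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Fix $d\ge3$, and let $\A$ be an $n$-variate order-$d$ tensor with independent Rademacher or
Gaussian entries. Its maximum $\Amax$ on the unit sphere has order $\sqrt n$. Bhattiprolu,
Guruswami and Lee showed that degree-$q$ Sum of Squares (SoS) certifies this maximum within a
factor $(\widetilde O(n)/q)^{d/4-1/2}$. The known lower bounds for $q\gg d$ lose a power of $q$.
We prove the following for the value $B$ of the relaxation, for every even $q$ with
$4d\le q\le n$, with probability $1-e^{-\Omega(n)}$.
\begin{itemize}
\item The certificate needs no logarithmic factor:
\[ B~\le~\Amax\cdot O_d\big((n/q)^{d/4-1/2}\big). \]
\item The exponent of $q$ is optimal throughout the hierarchy:
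\[ B~\ge~\Amax\cdot\Omega_d\bigg(\Big(\frac{n}{q\log(en/q)}\Big)^{d/4-1/2}\bigg). \]
\end{itemize}
This determines the SoS degree needed for a given quality of certificate up to one logarithm,
and answers a question of Hopkins, Shi and Steurer to that accuracy. The lower bound uses no graph
matrices. It factors the pseudo-calibrated moment matrix exactly, as a formal power series,
and bounds the factor entry by entry.
\end{abstract}

\section{Introduction}

The maximum of a random quadratic form on the unit sphere of $\R^n$ is an eigenvalue, so one can
certify efficiently that it is $O(\sqrt n)$. For a random tensor $\A\in\R^{[n]^d}$ of fixed
order $d\ge3$, the maximum
\[
\Amax:=\max_{\|x\|=1}\A(x),\qquad \A(x):=\ip{\A}{x^{\otimes d}},
\]
still has order $\sqrt n$ \cite{TS14}. However, the best bounds that we know how to certify in
polynomial time have order $n^{d/4}$. Certifying $\Amax$ is the refutation version of tensor PCA
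\cite{MR14,HSS15}, and a dense analogue of refuting random XOR formulas.

The Sum of Squares hierarchy gives better certificates in exchange for more time. Its degree-$q$
relaxation is a semidefinite program of size $n^{O(q)}$, whose value we denote by $\SoS_q(\A)$.
Bhattiprolu, Guruswami and Lee \cite{BGL17} proved that, with high probability,
\begin{equation}\label{eq:bgl}
\SoS_q(\A)/\Amax\le\big(\widetilde O(n)/q\big)^{d/4-1/2}\qquad(q\le n).
\end{equation}
They gave an essentially matching lower bound when $q=d$. Later lower bounds \cite{HKP17,PR20}
reach degree $n^{\varepsilon}$, but have $q^{O(1)}$ where \eqref{eq:bgl} has $q$. They leave open
whether SoS can beat \eqref{eq:bgl} by a polynomial factor in subexponential time. We show that
it cannot. We also remove the logarithms from \eqref{eq:bgl}.

\subsection{Our Results}

Throughout, $d\ge3$ is fixed, and $c,C$ are positive constants that depend only on $d$ and may
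change from line to line. A \emph{random $d$-tensor} has i.i.d.\ Rademacher entries or i.i.d.\
standard Gaussian entries.

\medskip\noindent\textbf{Certificates without logarithms.}
\begin{theorem}\label{thm:upper}
Let $\A\in\R^{[n]^d}$ be a random $d$-tensor, and let $q$ be even with $4d\le q\le n$. With
probability at least $1-Ce^{-cn}$,
\[
\frac{\SoS_q(\A)}{\Amax}~\le~C\Big(\frac nq\Big)^{d/4-1/2}.
\]
\end{theorem}

\noindent\textbf{A lower bound with the same exponent.} The next theorem is our main result.
\begin{theorem}\label{thm:lower}
Let $\A\in\R^{[n]^d}$ be a random $d$-tensor, and let $q$ be even with $d\le q\le n$. With
probability at least $1-Ce^{-cn}$,
\[
\frac{\SoS_q(\A)}{\Amax}~\ge~c\Big(\frac n{q\log(en/q)}\Big)^{d/4-1/2}.
\]
\end{theorem}

Hopkins, Shi and Steurer \cite{HSS15} asked what degree is needed to certify the bound
$n^{3/4-\delta}$ when $d=3$. The two theorems give $n^{4\delta}$, up to a factor $O(\log n)$.
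More generally, solving for $q$ yields the following.

\begin{corollary}
Fix $0<\delta<(d-2)/4$. With high probability, the least $q$ such that
$\SoS_q(\A)\le n^{d/4-\delta}$ lies between $c\,n^{4\delta/(d-2)}/\log n$ and
$C\,n^{4\delta/(d-2)}$.
\end{corollary}

\begin{remark}
The two theorems differ by a factor $\log(en/q)$ in the degree. We do not know how to remove it,
and we do not track the dependence of the constants on $d$.
\end{remark}

\subsection{Related Work}

\noindent\textbf{Upper Bounds.}
Flattening and Cauchy--Schwarz give certificates of order about $n^{d/4}$ at constant degree
\cite{MR14,HSS15}. The trade-off \eqref{eq:bgl} is from \cite{BGL17}; Raghavendra, Rao and Schramm
\cite{RRS17} independently obtained results of the same kind. Wein, El Alaoui and Moore
\cite{WEM19} simplified these methods using Kikuchi matrices, which are indexed by $\ell$-subsets
of $[n]$ and certify bounds on the hypercube.

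Logarithms have since been removed from the norms of Kikuchi matrices. Kothari and Xu \cite{KX26}
did so for all $d$ and $\ell\le n^{\delta}$, with $\delta$ a constant. Bandeira, Kunisky,
Nizi\'c-Nikolac, Pesenti and Wang \cite{BKNPW26} reached $\ell\le cn/\log^2n$ for even $d$.
Schmidhuber and Hastings \cite{SH26} treated sparse XOR for $\ell\log n\le n^{1-\delta}$.
Theorem~\ref{thm:upper} is the counterpart of these results on the sphere. It covers both parities
of $d$ and all degrees up to $n$, and its proof is different.

\medskip\noindent\textbf{Lower Bounds.}
The lower bounds of \cite{HSS15} and \cite{BGL17} concern $q=4$ and $q=d$, respectively. Hopkins,
Kothari, Potechin, Raghavendra, Schramm and Steurer \cite{HKP17}, and then Potechin and Rajendran
\cite{PR20}, applied the pseudo-calibration method of \cite{BHK16}. At degree $n^\varepsilon$ they
obtain the value $n^{d/4-O(\varepsilon)}$, without a matching constant in the exponent. To our
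knowledge these were the best bounds for growing degree; see also the recent account in
\cite{Gho26}. Theorem~\ref{thm:lower} gives $n^{d/4-\varepsilon(d-2)/4}$ up to logarithms, for
every $0<\varepsilon\le1$.

This exponent was known to be optimal for low-degree polynomial tests \cite{KWB19}, which does not
imply a bound for SoS. The analogous SoS trade-off for \emph{sparse} constraint satisfaction
problems is known \cite{Gri01,Sch08,KMOW17}, and the general bound of \cite{KMOW17} also loses a
logarithm in the degree. Those proofs need the constraint hypergraph to be an expander, whereas
our hypergraph is complete.

\subsection{Organization}
Section~\ref{sec:prelim} defines the relaxation and reduces both theorems to bounds on
expectations. Section~\ref{sec:overview} describes the proofs and the origins of their
ingredients. Theorem~\ref{thm:upper} is proved in Section~\ref{sec:even} for even $d$, and in
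Appendix~\ref{app:odd} for odd $d$. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}.

\section{Notation and Preliminaries}\label{sec:prelim}

For $\alpha\in\N^n$ we write $|\alpha|=\sum_i\alpha_i$, $\alpha!=\prod_i\alpha_i!$ and
$x^\alpha=\prod_ix_i^{\alpha_i}$. Sets are identified with their indicator vectors. The operator
and Frobenius norms of a matrix are $\|M\|$ and $\|M\|_F$, and $\|\cdot\|_2$, $\|\cdot\|_4$ are
$L^2$ and $L^4$ norms. Logarithms are natural. We use hypercontractivity \cite{OD14} in the form
$\|g\|_4\le3^{j/2}\|g\|_2$, for a polynomial $g$ of degree at most $j$ in independent standard
Gaussians or in independent uniform signs.

\subsection{SoS Hierarchy}
A \emph{degree-$q$ pseudo-expectation on the sphere} is a linear functional $\PE$ on real
polynomials of degree at most $q$ such that
\[
\PE1=1,\qquad \PE g^2\ge0\quad(\deg g\le q/2),\qquad
\PE\big[g\cdot(\|x\|^2-1)\big]=0\quad(\deg g\le q-2).
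\]
We let $\SoS_q(f)$ be the maximum of $\PE f$ over these functionals, and put
$\SoS_q(\A):=\SoS_q(\A(x))$. This value is non-increasing in $q$. We extend $\PE$ linearly to
complex polynomials, and define the seminorm $\sosn g:=\max_{\PE}|\PE g|$.

\begin{fact}\label{fact:holder}
If $w$ is a sum of squares and $k\deg w\le q$, then $\PE w^j\le(\PE w^k)^{j/k}$ for $1\le j\le k$.
\end{fact}
\begin{proof}
For $1\le j<k$ and every real $a$, the polynomial $w^{j-1}(w-a)^2$ is a sum of squares. Hence
$(\PE w^j)^2\le\PE w^{j-1}\cdot\PE w^{j+1}$, so the sequence $\PE w^j$ is log-convex.
\end{proof}

\begin{remark}
The relaxation in \cite{BGL17} imposes only $\PE\|x\|^q=1$. Its value is at least ours, so
Theorem~\ref{thm:lower} applies to it. Our proof of Theorem~\ref{thm:upper} uses the sphere
constraint only through $\PE\|x\|^{2j}\le1$ for $2j\le q$. By Fact~\ref{fact:holder}, that theorem
applies as well.
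\end{remark}

\subsection{Reduction to Expectations}
Let $q\ge2d$, and let $\Phi(\A)$ be either $\SoS_q(\A)$ or $\Amax$. Then $\Phi$ is a maximum of
linear forms $\ip\A{\PE x^{\otimes d}}$ with $\|\PE x^{\otimes d}\|^2\le\PE\|x\|^{2d}\le1$. So it is
convex, positively homogeneous and $1$-Lipschitz. Gaussian concentration and Talagrand's convex
concentration inequality \cite{Led01} give
\begin{equation}\label{eq:conc}
\Pr\big[\,|\Phi-\E\Phi|>t\,\big]\le Ce^{-ct^2}.
\end{equation}
This also holds when a fixed set of entries of $\A$ is replaced by zeros. By Jensen's inequality,
such a replacement does not increase $\E\Phi$. Also by Jensen's inequality, the mean of $\Phi$ for
Gaussian entries is at least $\sqrt{2/\pi}$ times its mean for Rademacher entries.

Keeping only the Rademacher entries indexed by $(1,\dots,1,i)$ with $i\ge2$ shows that
$\E\Amax\ge c\sqrt n$. It now suffices to prove, for $4d\le q\le n$, that
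\begin{align}
\E\,\SoS_q(\A)&\le C\sqrt n\,(n/q)^{d/4-1/2}&&\text{for Gaussian entries,}\label{eq:U}\\
\E\,\SoS_q(\A)&\ge c\sqrt n\,\big(n/(q\log(en/q))\big)^{d/4-1/2}
&&\text{for Rademacher entries.}\label{eq:L}
\end{align}
Indeed, the case $q\in\{n-1,n\}$ of \eqref{eq:U} gives $\E\Amax\le C\sqrt n$. Both right-hand sides
are at least $c\sqrt n$, since $q\log(en/q)\le n$. So both theorems follow from \eqref{eq:conc}.
The case $q<4d$ of Theorem~\ref{thm:lower} follows by monotonicity in $q$. We may assume throughout
that $n$ is large in terms of $d$.

\section{Overview of our Methods}\label{sec:overview}

\subsection{Overview of the Upper Bound}
As in \cite{BGL17,RRS17}, we represent $\A(x)^k$ by a tensor power of a flattening of $\A$,
symmetrize rows and columns separately, and estimate a trace moment. We symmetrize each of the $d$
tensor slots on its own. Each term of the Wick expansion then factors into $d/2$ equal weights.
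We bound all but one of them by their maximum. The sum of the remaining weight is the same trace
moment for $d=2$, which is controlled by the norm of a Gaussian matrix. No walks have to be
counted, and no logarithm appears.

\subsection{Overview of the Lower Bound}
We start from pseudo-calibration \cite{BHK16,HKP17}. Let $x$ be a standard Gaussian vector, and let
$L=\prod_e(1+t_ex^e)$, where $e$ ranges over hyperedges and $t_e$ is a small random sign. The
candidate pseudo-density is the truncation of $L$ at degree $D$ in $t$. The difficulty is to show
that it is non-negative on squares.

We treat the $t_e$ as formal variables and construct an exact factorization $L=R^*R$, in which
the operator $R$ does not increase degree in $x$. It has two useful properties.

\medskip\noindent\textbf{Support.}
A hypergraph $H$ can contribute to the column $\beta$ of $R$ only if it has at most $d/2$ vertices
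outside $\beta$ per distinct edge. Otherwise $H$ contains an expanding part, which can be integrated
out. This adapts the closure arguments for sparse instances \cite{Gri01,Sch08,KMOW17}. The point is
that it is applied to one monomial of $R$ at a time, so the instance itself need not expand.

\medskip\noindent\textbf{Size.}
The coefficient of $H$ in $R$ is at most $C^{|H|}$ times the monomial in $x$ that $H$ determines.
Solving $L=R^*R$ by naive recursion risks a factorial in $|H|$, which would cost a power of $q$.
We obtain $R$ from a commutator flow, as in the Toda form of the QR algorithm \cite{Sym82}. We then
majorize the flow by a Hamilton--Jacobi equation, a device from the theory of cluster expansions
\cite{BK87}.

\medskip
With these two properties, the second moment of an entry of $R$ reduces to a hypergraph count like
the one for the low-degree likelihood ratio \cite{KWB19}. The terms of $R$ decay geometrically up
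to order $D$. Truncation therefore changes each entry of the Gram matrix $R^*R$ by
$e^{-\Omega(D)}$. There are $(n/q)^{O(q)}$ entries, so $D\approx q\log(n/q)$ suffices. This last step
is the only source of the logarithm.

\section{Upper Bounds for Even Degree Tensors}\label{sec:even}

Put
\[
k:=\lfloor q/(4d)\rfloor,\qquad p:=\lceil\log(en/k)\rceil,\qquad N:=kp .
\]
Then $N\le2n$ and $(n/k)^k\le e^N$. Let $\A,\A'$ be independent Gaussian tensors, and let
$Z=(\A+i\A')/\sqrt2$. The entries of $Z$ are standard complex Gaussians, and
$\SoS_q(\A)\le\sqrt2\sosn{Z(x)}$.

Let $\Pi$ be the orthogonal projection of $(\C^n)^{\otimes k}$ onto its symmetric subspace. Given an
$[n]^s\times[n]^s$ matrix $S$, we view $S^{\otimes k}$ as an operator on
$((\C^n)^{\otimes k})^{\otimes s}$. Here the $i$th copy of $S$ acts on the $i$th factor of each of
the $s$ slots. Define
\[
M_S:=\Pi^{\otimes s}\,S^{\otimes k}\,\Pi^{\otimes s},\qquad
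g_S(x):=(x^{\otimes s})^TSx^{\otimes s}.
\]

\begin{lemma}\label{lem:cert}
If $s\le d$, then $\sosn{g_S}\le\|M_S\|^{1/k}$. Consequently, for random $S$,
\[
\E\sosn{g_S}\le\big(\E\Tr(M_SM_S^*)^p\big)^{1/(2N)}.
\]
\end{lemma}
\begin{proof}
The vector $v=x^{\otimes sk}$ is fixed by $\Pi^{\otimes s}$, so $g_S^k=v^TM_Sv$. Both
$\|v\|^2\|M_Sv\|^2-|v^TM_Sv|^2$ and $\|M_S\|^2\|v\|^2-\|M_Sv\|^2$ are sums of squares, the first by
Lagrange's identity. Since $4sk\le q$, we get $\PE|g_S|^{2k}\le\|M_S\|^2$. By Cauchy--Schwarz and
Fact~\ref{fact:holder}, $|\PE g_S|^2\le\PE|g_S|^2\le\|M_S\|^{2/k}$. The second claim is Jensen's
inequality.
\end{proof}

Consider permutations of the $N$-element set $[p]\times[k]$. Call the first coordinate $b(u)$ of an
element $u$ its \emph{block}. Let $\Sigma$ be the group of permutations that preserve every block,
and let $\zeta$ be the cyclic shift $(a,i)\mapsto(a+1,i)$, with $p+1$ read as $1$. Writing $\cyc$
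for the number of cycles, define
\[
w_n(\pi):=\frac1{|\Sigma|}\sum_{\sigma\in\Sigma}n^{\cyc(\sigma\pi)},\qquad
W(\pi):=w_n(\pi)\,w_n(\zeta\pi).
\]

\begin{lemma}\label{lem:wick}
If $S$ is an $[n]^r\times[n]^r$ matrix of independent standard complex Gaussians, then
$\E\Tr(M_SM_S^*)^p=\sum_\pi W(\pi)^r$.
\end{lemma}
\begin{proof}
The trace equals $\Tr\big(S^{\otimes k}\Pi^{\otimes r}(S^*)^{\otimes k}\Pi^{\otimes r}\big)^p$. It
contains $N$ copies of $S$ and $N$ copies of $\bar S$, each family indexed by $[p]\times[k]$. Wick's
formula sums over permutations $\pi$, where copy $u$ of $S$ is paired with copy $\pi u$ of $\bar S$.

Fix $\pi$ and one of the $r$ slots. Let $j_u$ and $j'_u$ be the column indices of the copies of $S$
and $\bar S$ in this slot. The projections between $S^{\otimes k}$ and $(S^*)^{\otimes k}$ impose
$j'_u=j_{\sigma u}$, averaged over $\sigma\in\Sigma$. The pairing imposes $j_u=j'_{\pi u}$. There are
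$n^{\cyc(\sigma\pi)}$ solutions, so the column indices contribute $w_n(\pi)$. The row indices of
block $a$ of $\bar S$ are joined to those of block $a+1$ of $S$, so they contribute $w_n(\zeta\pi)$.
Different slots have separate indices and separate averages.
\end{proof}

\begin{lemma}\label{lem:W}
We have $\max_\pi W(\pi)\le(Cn/k)^N$ and $\sum_\pi W(\pi)\le(Cn)^N$.
\end{lemma}
\begin{proof}
Let $h$ be the number of $u$ with $b(\pi u)\ge b(u)$, and let $\sigma\in\Sigma$. In each cycle of
$\sigma\pi$, an element with the smallest block is counted by $h$. Hence $\cyc(\sigma\pi)\le h$.
In each cycle of $\sigma\zeta\pi$, an element $u$ with the largest block has $b(\pi u)<b(u)$ or
$b(\pi u)=p$. Hence $\cyc(\sigma\zeta\pi)\le N-h+k$. Comparing dimension $n$ with dimension $k$,
\[
W(\pi)\le(n/k)^{N+k}\,w_k(\pi)\,w_k(\zeta\pi).
\]
For any permutation, $w_k$ is the trace on $(\C^k)^{\otimes N}$ of a permutation operator times a
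projection of rank $\binom{2k-1}k^p\le4^N$. So $w_k\le4^N$. The first bound follows from
$(n/k)^k\le e^N$.

For the second bound, apply Lemma~\ref{lem:wick} with $r=1$ and an $n\times n$ Gaussian matrix $X$.
The matrix $M_X$ has norm at most $\|X\|^k$ and rank at most $\binom{n+k-1}k\le C^N$. The standard
bound $\E\|X\|\le C\sqrt n$ and Gaussian concentration give
$\E\|X\|^{2N}\le(C(n+N))^N\le(Cn)^N$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:U} for $d=2r$]
Let $S$ be the $[n]^r\times[n]^r$ flattening of $Z$, so that $g_S=Z(x)$. By Lemmas~\ref{lem:wick}
and~\ref{lem:W},
\[
\E\Tr(M_SM_S^*)^p\le(Cn/k)^{(r-1)N}(Cn)^N.
\]
Lemma~\ref{lem:cert} gives $\E\sosn{Z(x)}\le C\sqrt n\,(n/k)^{(r-1)/2}$. Finally,
$(r-1)/2=d/4-1/2$ and $k\ge cq$.
\end{proof}

\section{Proof of the SoS Lower Bound}\label{sec:lower}

We prove \eqref{eq:L} for tensors of dimension $n+1$, which affects only the constants. Set
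\[
D:=\lceil C_0\,q\log(en/q)\rceil,
\]
where $C_0$ is a large absolute constant. Let $c_0\le1/d$ be a small constant depending on $d$,
chosen at the end. If $D>c_0n$, then \eqref{eq:L} follows from $\SoS_q(\A)\ge\Amax$. So we assume
$q\le D\le c_0n$. With $\nu:=\binom{n+q}q\le(2en/q)^q$, we choose $C_0$ so that
\begin{equation}\label{eq:D}
8\,\nu^2\,18^q\le2^D\qquad\text{and}\qquad D^2\le2^D .
\end{equation}

\subsection{An Exact Formal Factorization}

Let $\gamma$ be the standard Gaussian measure on $\R^n$. We give $\R[x]$ the inner product
$\ip g{g'}=\int gg'\,d\gamma$. Let $h_\alpha$, for $\alpha\in\N^n$, be the orthonormal Hermite basis,
and call $|\alpha|$ the \emph{level} of $h_\alpha$. An operator on $\R[x]$ has \emph{weight} $w$ if,
for each $\ell$, it maps level $\ell$ into level $\ell+w$. All our operators are finite sums of such
homogeneous parts. We call an operator \emph{triangular} if all its weights are at most $0$,
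that is, if it does not increase degree.

The operator $a_i=\partial/\partial x_i$ has weight $-1$, and its adjoint $a_i^*=x_i-a_i$ has
weight $+1$. Both have non-negative entries in the Hermite basis. They generate the Weyl algebra,
in which every element has a unique normal form $F=\sum F_{\alpha\beta}(a^*)^\alpha a^\beta$. We
identify a polynomial with the self-adjoint operator of multiplication by it. Write $F_0$ for the
part of $F$ of weight $0$, write $F_-$ for its part of negative weight, and put
\[
\cP(F):=F_-+\tfrac12F_0 .
\]
If $F$ is self-adjoint, then $\cP(F)+\cP(F)^*=F$.

Let $m:=2D+1$. Our set of \emph{edges} is $\cE:=\binom{[n]}d\times[m]$. It contains $m$ parallel
copies of each $d$-set, and these count as distinct edges. For $e=(S,i)$ we put $x^e:=x^S$. A
multiset $H$ of edges has size $|H|$, vertex set $V(H)$, and degree vector $\deg H\in\N^n$. Its set
of distinct edges is $\supp H$.

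Introduce commuting formal variables $t_e$ for $e\in\cE$. We work with power series in $t$ whose
coefficients are operators. The \emph{order} of a term is its degree in $t$, and $F^{(j)}$ is the
part of $F$ of order $j$. Let $\theta=\sum_et_e\,\partial/\partial t_e$, so that
$(\theta F)^{(j)}=jF^{(j)}$. Define
\[
L:=\prod_{e\in\cE}(1+t_ex^e),\qquad V:=L^{-1}\theta L=\sum_{e\in\cE}\frac{t_ex^e}{1+t_ex^e}.
\]
We define $R=\sum_Ht^HR_H$ by
\begin{equation}\label{eq:flow}
R^{(0)}=I,\qquad \theta R=BR,\qquad B:=\cP(RVR^{-1}).
\end{equation}
Since $V^{(0)}=0$, this expresses $jR^{(j)}$ through terms of $R$ of lower order. So there is a
unique solution, and each $R_H$ is a triangular element of the Weyl algebra. The construction
commutes with setting any of the variables $t_e$ to zero.

\begin{lemma}\label{lem:factor}
We have $R^*R=L$, and $B_0$ is self-adjoint.
\end{lemma}
\begin{proof}
Suppose that $R^*R=L$ through order $j-1$, and let $Y=RVR^{-1}$. Since $V^{(0)}=0$,
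\[
Y=(R^*)^{-1}(R^*R)VR^{-1}=(R^*)^{-1}(\theta L)R^{-1}\quad\text{through order }j.
\]
The last expression is self-adjoint. Hence, through order $j$, we have $B+B^*=Y$ and
\[
\theta(R^*R)=R^*(B+B^*)R=R^*RV=\theta L.
\]
This proves $R^*R=L$ by induction. It also shows that $Y$, and so $B_0=Y_0/2$, is self-adjoint.
\end{proof}

\subsection{The Support of the Factor}

For a set $U$ of vertices, let $N_H(U)$ be the set of distinct edges of $H$ that meet $U$.

\begin{lemma}\label{lem:support}
If $R_Hh_\beta\ne0$, then $|U|\le\frac d2|N_H(U)|$ for every $U\subseteq V(H)\setminus\supp\beta$.
\end{lemma}
\begin{proof}
Let $U\subseteq V(H)\setminus\supp\beta$ be an inclusion-minimal set that violates the inequality.
We show that $R_Hh_\beta=0$. Put $\cF:=N_H(U)$, which is non-empty. For non-empty
$\cF'\subseteq\cF$, the set $U\setminus V(\cF')$ is a proper subset of $U$, and it meets only edges
of $\cF\setminus\cF'$. Minimality gives $|U\setminus V(\cF')|\le\frac d2(|\cF|-|\cF'|)$. Therefore
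\begin{equation}\label{eq:expand}
|U\cap V(\cF')|>\tfrac d2|\cF'|\qquad\text{for all non-empty }\cF'\subseteq\cF .
\end{equation}

\smallskip\noindent\emph{Step 1: integrating out $U$ lowers degree.}
Let $\EU$ denote Gaussian integration over the variables $x_i$ with $i\in U$. It is an orthogonal
projection of weight $0$. We claim that the operator $\EU\,x^{\deg\cF'}$ strictly lowers degree for
each non-empty $\cF'\subseteq\cF$.

Let $\delta=\sum_{i\in U}(\deg\cF')_i$, and let $v_1$ be the number of vertices of $U$ that have
degree one in $\cF'$. By \eqref{eq:expand},
\[
v_1\ge2|U\cap V(\cF')|-\delta>d|\cF'|-\delta .
\]
The polynomial $\EU(x^{\deg\cF'}x^\alpha)$ vanishes unless all these $v_1$ vertices occur in
$\alpha$. In that case its degree is at most $(|\alpha|-v_1)+(d|\cF'|-\delta)<|\alpha|$. This proves
the claim. It follows that
\[
T:=\EU\prod_{e\in\cF}(1+t_ex^e)
\]
is triangular, with $T_0=\EU$.

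\smallskip\noindent\emph{Step 2: comparing two factorizations.}
Set $t_e=0$ for $e\notin\supp H$. This does not change $R_H$. Let $L',R',B'$ be obtained by also
setting $t_e=0$ for $e\in\cF$. They involve only $a_i$ and $a_i^*$ with $i\notin U$, so they commute
with $\EU$. Thus $\EU L=L'T$. By Lemma~\ref{lem:factor}, this reads $\EU R^*R=R'^*R'T$, or
\[
O:=(R'^*)^{-1}\,\EU\,R^*=R'\,T\,R^{-1}.
\]
The first expression for $O$ has only non-negative weights, and the second has only non-positive
weights. So $O$ has weight $0$, and
\[
O=((R'_0)^*)^{-1}\,\EU\,R_0^*=R'_0\,\EU\,R_0^{-1}.
\]
We have $\theta R_0=B_0R_0$ and $\theta R'_0=B'_0R'_0$, where $B_0$ and $B'_0$ are self-adjoint.
Applying $\theta$ to the two expressions gives
\[
\theta O=-B'_0O+OB_0\qquad\text{and}\qquad\theta O=B'_0O-OB_0 .
\]
Hence $\theta O=0$, and $O$ equals its constant term $\EU$. So $\EU R^*=R'^*\EU$, and taking adjoints
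gives $R\,\EU=\EU R'=R'\,\EU$.

Since $U$ avoids $\supp\beta$, we have $\EU h_\beta=h_\beta$. Thus $Rh_\beta=R'h_\beta$ does not
involve any $t_e$ with $e\in\cF$. The monomial $t^H$ does involve these variables, so
$R_Hh_\beta=0$.
\end{proof}

\subsection{The Size of the Coefficients}

For $F,G$ in the Weyl algebra, write $F\ll G$ if $|F_{\alpha\beta}|\le G_{\alpha\beta}$ for all
$\alpha,\beta$. For series in $t$, we require this of each coefficient. Below, $\Delta$ and $\nabla$
are the Laplacian and gradient in $x$. Expressions such as $\Delta g$ and $\partial_ig$ denote
multiplication by the differentiated polynomial.

\begin{lemma}\label{lem:rules}
Let $g,g'$ be polynomials, and suppose that $F\ll g$ and $G\ll g'$. Then:
\begin{enumerate}
\item[(a)] $\cP(F)\ll g$, \ $FG\ll gg'$, \ and \ $FG-GF\ll2\,\nabla g\cdot\nabla g'$.
\item[(b)] $|\ip{h_\alpha}{Fh_\beta}|\le\ip{h_\alpha}{gh_\beta}$ for all $\alpha,\beta$.
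\end{enumerate}
Moreover, every monomial satisfies $0\ll x^\kappa$ and
$e^{2\Delta}x^\kappa\ll5^{|\kappa|/2}x^\kappa$.
\end{lemma}
\begin{proof}
Associate with $F$ its symbol $\widehat F(z,w)=\sum F_{\alpha\beta}z^\alpha w^\beta$. The usual
normal-ordering formulas are
\[
\widehat{FG}=\sum_{\kappa\in\N^n}\frac1{\kappa!}\,
\partial_w^\kappa\widehat F\cdot\partial_z^\kappa\widehat G,
\qquad\widehat g(z,w)=(e^{\Delta/2}g)(z+w).
\]
The first gives $FG\ll gg'$, and $\cP(F)\ll g$ is immediate. The second shows that
$\widehat{\partial_ig}=\partial_{z_i}\widehat g=\partial_{w_i}\widehat g$. Therefore the symbol of
$\nabla g\cdot\nabla g'$ is
\[
\sum_\kappa\frac{|\kappa|}{\kappa!}\,\partial_w^\kappa\widehat g\cdot\partial_z^\kappa\widehat{g'} .
\]
This dominates the terms with $\kappa\ne0$ in $\widehat{FG}$, and by symmetry those in
$\widehat{GF}$. The terms with $\kappa=0$ cancel in the commutator. This proves (a).

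Part (b) holds because each $(a^*)^\alpha a^\beta$ has non-negative entries in the Hermite basis.
Finally, the symbols of $x^\kappa$ and $e^{2\Delta}x^\kappa$ come from $e^{\Delta/2}x^\kappa$ and
$e^{5\Delta/2}x^\kappa$. Both have non-negative coefficients, and the terms containing $\Delta^j$
differ by the factor $5^j$, where $j\le|\kappa|/2$.
\end{proof}

\begin{lemma}\label{lem:size}
For every multiset $H$ of edges, $R_H\ll(2\cdot5^{d/2})^{|H|}\,x^{\deg H}$.
\end{lemma}
\begin{proof}
For $s\in[0,1]$, let $R(s)$ be $R$ with each $t_e$ replaced by $st_e$. For $s,s'\in[0,1]$, put
\[
V_{s'}:=\sum_e\frac{t_ex^e}{1+s't_ex^e},\qquad Y_{s'}(s):=R(s)V_{s'}R(s)^{-1},\qquad
\overline V:=\sum_e\frac{t_ex^e}{1-t_ex^e}.
\]
Then $V_{s'}\ll\overline V$. Equation \eqref{eq:flow} becomes
$\frac{d}{ds}R(s)=\cP(Y_s(s))\,R(s)$. Consequently, with $[F,G]=FG-GF$,
\begin{equation}\label{eq:lax}
Y_{s'}(s)=V_{s'}+\int_0^s\big[\cP(Y_r(r)),\,Y_{s'}(r)\big]\,dr .
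\end{equation}

Define the formal series $u(s):=\log\big(e^{2s\Delta}e^{\overline V}\big)$. It has no term of order
$0$, and each of its coefficients is a polynomial in $s$ and $x$. The heat equation for $e^{u}$
gives
\begin{equation}\label{eq:hj}
u(s)=\overline V+\int_0^s\big(2\Delta u(r)+2\,\nabla u(r)\cdot\nabla u(r)\big)\,dr .
\end{equation}
By induction on the order, and within each order on the power of $s$, all coefficients of $u$ as a
series in $t,x,s$ are non-negative. In particular, $u(s)\ll u(1)$.

We claim that $Y_{s'}(s)\ll u(s)$ for all $s,s'\in[0,1]$. The series $Y_{s'}(s)$ have no term of
order $0$. So the order-$j$ part of the commutator in \eqref{eq:lax} involves only their terms of
order less than $j$. By induction and Lemma~\ref{lem:rules}(a), it is dominated by the order-$j$
part of $2\nabla u(r)\cdot\nabla u(r)$. Comparing \eqref{eq:lax} with \eqref{eq:hj} proves the claim.

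Integrating the equation for $R(s)$ now gives
\[
R=\sum_{i\ge0}\int_{1>s_1>\dots>s_i>0}\cP(Y_{s_1}(s_1))\cdots\cP(Y_{s_i}(s_i))\,ds
~\ll~\sum_{i\ge0}\frac{u(1)^i}{i!}=e^{2\Delta}e^{\overline V}.
\]
For $j\ge1$, the coefficient of $y^j$ in $\exp(y/(1-y))$ is $\sum_{i\ge1}\binom{j-1}{i-1}/i!\le2^j$.
So the coefficient of $t^H$ in $e^{\overline V}$ is $x^{\deg H}$ times a number in $[0,2^{|H|}]$. The
last assertion of Lemma~\ref{lem:rules} completes the proof.
\end{proof}

\subsection{Second Moments and Positivity}

We now substitute
\[
t_e=\frac{\lambda}{\sqrt m}\,\epsilon_e,\qquad\lambda:=c_1\,n^{-d/4}D^{1/2-d/4},
\]
where the $\epsilon_e$ are independent uniform signs and $c_1>0$ is a small constant depending on
$d$. We substitute only into the finite sums $R^{(j)}$ and $L^{(j)}$ with $j\le D$, so convergence
is not an issue. From now on $\E$ is the expectation over the signs. As $R^{(j)}$ is triangular, it
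preserves the $\nu$-dimensional space of polynomials of degree at most $q$. We write
$\|R^{(j)}\|_F$ for its Frobenius norm on that space.

\begin{lemma}\label{lem:second}
If $c_1$ is small enough, then $\E\|R^{(j)}\|_F^2\le\nu^2\,18^q\,16^{-j}$ for $0\le j\le D$.
\end{lemma}
\begin{proof}
The case $j=0$ is clear. Fix $1\le j\le D$ and $\alpha,\beta$ with $|\alpha|,|\beta|\le q$. Put
$r_H:=\ip{h_\alpha}{R_Hh_\beta}$. Then
\begin{equation}\label{eq:second}
\E\ip{h_\alpha}{R^{(j)}h_\beta}^2
=\Big(\frac{\lambda^2}m\Big)^j\sum_{|K|=j}\ \sum_{\substack{H+H'=2K\\|H|=|H'|=j}}r_H\,r_{H'} ,
\end{equation}
where $K,H,H'$ are multisets of edges. For each $K$ there are at most
$\prod_e(2K_e+1)\le3^j$ pairs $(H,H')$. Write $\kappa:=\deg K$, so that $|\kappa|=dj$.

\smallskip\noindent\emph{Size of a term.}
By Lemma~\ref{lem:size}, Lemma~\ref{lem:rules}(b) and hypercontractivity,
\[
|r_H|\le C^j\,\|h_\alpha\|_4\|h_\beta\|_4\,\|x^{\deg H}\|_2\le C^j\,3^q\sqrt{(\deg H)!}\,.
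\]
Here we used $\int x_1^{2i}\,d\gamma=(2i-1)!!\le2^ii!$. Since
$(\deg H)!\,(\deg H')!\le(2\kappa)!\le4^{dj}(\kappa!)^2$, we get
\begin{equation}\label{eq:term}
|r_H\,r_{H'}|\le C^j\,9^q\,\kappa!\,.
\end{equation}

\smallskip\noindent\emph{Number of degree vectors.}
Suppose that $r_Hr_{H'}\ne0$. Apply Lemma~\ref{lem:support} to $H$ with
$U=V(H)\setminus\supp\beta$, and to $H'$ with $U'=V(H')\setminus(V(H)\cup\supp\beta)$. An edge that
meets $U'$ does not belong to $H$. So $N_H(U)$ and $N_{H'}(U')$ are disjoint subsets of $\supp K$,
and
\[
|V(K)\setminus\supp\beta|=|U|+|U'|\le\tfrac d2|\supp K|\le\tfrac{dj}2 .
\]
Thus $\kappa$ is supported on $\supp\beta$ together with a set of $\lfloor dj/2\rfloor\le n$
vertices. There are at most $(Cn/j)^{dj/2}$ choices for this set. Given the set, there are at most
$2^{dj+dj/2+q}$ choices for $\kappa$. So the number of relevant $\kappa$ is at most
\begin{equation}\label{eq:kappas}
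C^j\,2^q\,(n/j)^{dj/2}.
\end{equation}

\smallskip\noindent\emph{Number of multisets with a given degree vector.}
Forgetting the labels in $[m]$ turns $K$ into a multiset $\bar K$ of $d$-sets. Since $j\le m$, each
$\bar K$ arises from
\[
\prod_S\binom{m+\bar K_S-1}{\bar K_S}\le\frac{(2m)^j}{\prod_S\bar K_S!}
\]
multisets $K$. The sum of $j!/\prod_S\bar K_S!$ over all $\bar K$ with degree vector $\kappa$ counts
sequences of $j$ sets. Listing each set in increasing order maps these sequences injectively to
words in which the letter $i$ occurs $\kappa_i$ times. Hence
\begin{equation}\label{eq:Ks}
\#\{K:\deg K=\kappa\}\le(2m)^j\,\frac{(dj)!}{j!\,\kappa!}\le\frac{(Cm)^j\,j^{(d-1)j}}{\kappa!}.
\end{equation}

Multiplying \eqref{eq:term}, \eqref{eq:kappas} and \eqref{eq:Ks}, we find that \eqref{eq:second} is at
most
\[
18^q\big(C\lambda^2n^{d/2}j^{d/2-1}\big)^j\le18^q\,(Cc_1^2)^j .
\]
Take $Cc_1^2\le1/16$ and sum over the $\nu^2$ pairs $(\alpha,\beta)$.
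\end{proof}

Define
\[
L^{\le D}:=\sum_{j\le D}L^{(j)},\qquad
\eta:=\sum_{\substack{a,b\le D\\a+b>D}}\|R^{(a)}\|_F\|R^{(b)}\|_F,\qquad
\rho:=L^{\le D}+\eta+1 .
\]
Here $\rho$ is a random polynomial in $x$, and $\eta$ is a random number.

\begin{lemma}\label{lem:psd}
For every choice of the signs and every $g$ with $\deg g\le q$, we have
$\int\rho g^2\,d\gamma\ge\|g\|_2^2$. If $g$ is fixed and $\|g\|_2=1$, then
$\cZ:=\int\rho g^2\,d\gamma$ satisfies $\E\cZ\le3$ and $(\E\cZ^2)^{1/2}\le2^D$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:factor},
\begin{equation}\label{eq:gram}
\int L^{\le D}g^2\,d\gamma=\sum_{a+b\le D}\ip{R^{(a)}g}{R^{(b)}g}
\ge\Big\|\sum_{j\le D}R^{(j)}g\Big\|_2^2-\eta\,\|g\|_2^2 .
\end{equation}
This proves the first claim. Lemma~\ref{lem:second}, Cauchy--Schwarz and \eqref{eq:D} give
$\E\eta\le D^2\nu^218^q4^{-D}\le1$. Since $\E L^{\le D}=1$, we have $\E\cZ\le3$.

Let $\Gamma:=\sum_{j\le D}\|R^{(j)}\|_F\ge1$. The equality in \eqref{eq:gram} shows that
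$\cZ\le\Gamma^2+1\le2\Gamma^2$. The entries of $R^{(j)}$ have degree at most $j$ in the signs.
Hypercontractivity, applied to each entry, gives
$(\E\|R^{(j)}\|_F^4)^{1/2}\le3^j\,\E\|R^{(j)}\|_F^2$. Therefore
\[
(\E\Gamma^4)^{1/4}\le\nu\,18^{q/2}\sum_{j\ge0}(\sqrt3/4)^j\le2\,\nu\,18^{q/2}.
\]
The last claim now follows from \eqref{eq:D}.
\end{proof}

\subsection{Final Construction}

\noindent\textbf{The pseudo-expectation.}
We move from $\R^n$ to the unit sphere of $\R^{n+1}$ by inverse stereographic projection:
\[
\phi(x):=\frac{\big(2\sqrt n\,x,\ n-\|x\|^2\big)}{n+\|x\|^2}.
\]
Let $g_0$ be the multiple of $(n+\|x\|^2)^{q/2}$ with $\|g_0\|_2=1$, and let $\mu$ be the probability
measure $g_0^2\,d\gamma$. For a polynomial $f$ on $\R^{n+1}$ of degree at most $q$, define
\[
\PE f:=\frac1\cZ\int\rho\cdot(f\circ\phi)\,d\mu,\qquad\cZ:=\int\rho\,d\mu\ge1 .
\]
The sphere constraint holds because $\|\phi(x)\|=1$. If $\deg f\le q/2$, then
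$g_0\cdot(f\circ\phi)$ is a polynomial of degree at most $q$, so $\PE f^2\ge0$ by
Lemma~\ref{lem:psd}. Thus $\PE$ is a degree-$q$ pseudo-expectation on the sphere, for every choice
of the signs.

For a $d$-set $S\subseteq[n]$ we have $\phi(x)^S=\psi(x)\,x^S$, where
\[
\psi(x):=\Big(\frac{2\sqrt n}{n+\|x\|^2}\Big)^d\le Cn^{-d/2}.
\]
We need the two estimates
\begin{equation}\label{eq:mu}
\int\psi\cdot(x^S)^2\,d\mu\ge cn^{-d/2},\qquad\int|x^S|^i\,d\mu\le(3di)^{di/2}\quad(i\ge1).
\end{equation}
Expanding $(n+\|x\|^2)^q$ shows that $\mu$ is a mixture of rotation-invariant laws under which
$\|x\|^2$ is chi-squared with $n+2l$ degrees of freedom, for $0\le l\le q$. Under each of them,
$\|x\|^2\ge n/2$ with probability at least $1/2$. On this event
$\psi\cdot\|x\|^{2d}\ge(2\sqrt n/3)^d$. The direction $x/\|x\|$ is independent of $\|x\|$, and the
mean of $((x/\|x\|)^S)^2$ is at least $(n+2d)^{-d}$. This gives the first estimate. Under the same
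laws, since $l\le n$, the mean of $x_1^{2i}$ is
\[
(2i-1)!!\prod_{a=0}^{i-1}\frac{n+2l+2a}{n+2a}\le(3i)^i .
\]
H\"older's inequality then gives the second estimate.

\medskip\noindent\textbf{The instance.}
For each $d$-set $S\subseteq[n]$, let $\xi_S$ be the majority of the $m$ signs $\epsilon_{(S,i)}$.
As $m$ is odd, the $\xi_S$ are independent uniform signs. Put
\[
f_\xi(y):=\sum_S\xi_S\,y^S,\qquad\Phi:=\SoS_q(f_\xi).
\]
The polynomial $f_\xi$ is obtained from a Rademacher tensor of dimension $n+1$ by keeping only the
entries indexed by increasing tuples in $[n]^d$. By Section~\ref{sec:prelim}, $\Phi$ satisfies
\eqref{eq:conc}, and it suffices to bound $\E\Phi$ from below. The uniform measure on the sphere
shows that $\Phi\ge0$.

\begin{lemma}\label{lem:value}
If $c_1$ is small enough, then $\E[\cZ\cdot\PE f_\xi]\ge c\lambda n^{d/2}$, where $c$ does not depend
on $c_0$ or $c_1$.
\end{lemma}
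\begin{proof}
By symmetry $\int\psi\,x^S\,d\mu=0$, so the constant $\eta+1$ in $\rho$ contributes nothing. Thus
\[
\E[\cZ\cdot\PE f_\xi]=\sum_S\sum_{j\le D}\int\psi\,x^S\;\E[\xi_SL^{(j)}]\,d\mu .
\]
Only products of copies of $S$ survive in $\E[\xi_SL^{(j)}]$. So $\E[\xi_SL^{(j)}]=b_j\,(x^S)^j$, where
$b_j$ is $(\lambda/\sqrt m)^j$ times the sum of the degree-$j$ Fourier coefficients of majority. We
have $b_0=0$. Khintchine's inequality, and Parseval's identity with Cauchy--Schwarz, give
\[
b_1=\frac\lambda{\sqrt m}\,\E\Big|\sum_{i\in[m]}\epsilon_{(S,i)}\Big|\ge\frac\lambda2,\qquad
|b_j|\le\Big(\frac\lambda{\sqrt m}\Big)^j\binom mj^{1/2}\le\frac{\lambda^j}{\sqrt{j!}} .
\]
By \eqref{eq:mu}, the term $j=1$ contributes at least $c\lambda n^{-d/2}$ for each $S$. The other terms
contribute, in absolute value, at most
\[
Cn^{-d/2}\sum_{j=2}^D\frac{\lambda^j\,(3d(j+1))^{d(j+1)/2}}{\sqrt{j!}}
\le C\lambda n^{-d/2}\sum_{j\ge2}\big(C\lambda D^{(d-1)/2}\big)^{j-1}.
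\]
Now $\lambda D^{(d-1)/2}=c_1(D/n)^{d/4}\le c_1$. For small $c_1$, the other terms are therefore at
most half of the first. Summing over the $\binom nd$ sets $S$ proves the lemma.
\end{proof}

\begin{proof}[Proof of \eqref{eq:L}]
Fix $c_1$ so that Lemmas~\ref{lem:second} and~\ref{lem:value} hold. We have $\PE f_\xi\le\Phi$ and
$\cZ>0$. For any $t>0$, Lemma~\ref{lem:psd}, Cauchy--Schwarz and \eqref{eq:conc} give
\[
c\lambda n^{d/2}\le\E[\cZ\Phi]
\le3(\E\Phi+t)+2^D\big(\E(\Phi-\E\Phi-t)_+^2\big)^{1/2}
\le3\,\E\Phi+3t+C2^De^{-ct^2}.
\]
Take $t=C\sqrt D$. Since $\lambda n^{d/2}=c_1\sqrt D\,(n/D)^{d/4}$, we obtain
\[
\E\Phi\ge c\sqrt D\,(n/D)^{d/4}-C\sqrt D ,
\]
with constants independent of $c_0$. Choose $c_0$ so small that, for $D\le c_0n$, the second term is
at most half of the first. Then $\E\Phi\ge c\sqrt n\,(n/D)^{d/4-1/2}$. This proves \eqref{eq:L}, and
with it Theorem~\ref{thm:lower}.
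\end{proof}

\appendix
\section{Upper Bounds for Odd Degree Tensors}\label{app:odd}

Let $d=2r+1$, and keep the notation of Section~\ref{sec:even}. Write
$Z(x)=\sum_{\ell\in[n]}x_\ell\,z_\ell(x)$, where $z_\ell=g_{Z_\ell}$ and the $Z_\ell$ are independent
$[n]^r\times[n]^r$ standard complex Gaussian matrices. As in \cite{HSS15}, we apply Cauchy--Schwarz
and subtract the mean:
\begin{equation}\label{eq:cs}
\sosn{Z(x)}^2\le\sosn{\sum_\ell|z_\ell|^2}\le n+\sosn{\sum_\ell|z_\ell|^2-n\|x\|^{4r}}.
\end{equation}

We decouple the last term. Let $Z'$ be an independent copy of $Z$, with slices $z'_\ell$. Then
$\E\sum_\ell|z'_\ell|^2=n\|x\|^{4r}$ as a polynomial in $x$. Put
\[
X_\ell:=(Z_\ell+Z'_\ell)/\sqrt2,\qquad X'_\ell:=\overline{(Z_\ell-Z'_\ell)}/\sqrt2,\qquad
S:=\sum_\ell X_\ell\otimes X'_\ell .
\]
The matrices $X_\ell,X'_\ell$ are again independent standard complex Gaussian matrices. For real $x$,
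\[
\sum_\ell\big(|z_\ell|^2-|z'_\ell|^2\big)=2\operatorname{Re}\sum_\ell g_{X_\ell}\,g_{X'_\ell}
=2\operatorname{Re}g_S .
\]
Jensen's inequality and \eqref{eq:cs} give
\begin{equation}\label{eq:dec}
\E\sosn{Z(x)}^2\le n+2\,\E\sosn{g_S}.
\end{equation}

The matrix $S$ has $2r$ slots. Expand $\E\Tr(M_SM_S^*)^p$ as in Lemma~\ref{lem:wick}, with a pairing
$\pi$ for the copies of $X$ and a pairing $\pi'$ for the copies of $X'$. The first $r$ slots
contribute $W(\pi)^r$, and the other $r$ contribute $W(\pi')^r$. Copy $u$ of $S$ also has a summation
index $\ell$. This must agree with the indices of both copy $\pi u$ and copy $\pi'u$ of $\bar S$, which
leaves $n^{\cyc(\pi^{-1}\pi')}$ choices. Hence
\[
\E\Tr(M_SM_S^*)^p=\sum_{\pi,\pi'}W(\pi)^r\,W(\pi')^r\,n^{\cyc(\pi^{-1}\pi')} .
\]
For each $\pi$,
\[
\sum_{\pi'}n^{\cyc(\pi^{-1}\pi')}=n(n+1)\cdots(n+N-1)\le(3n)^N.
\]
We bound all the factors $W$ except one copy of $W(\pi)$ by their maximum. Lemma~\ref{lem:W} then
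gives
\[
\E\Tr(M_SM_S^*)^p\le(Cn/k)^{(2r-1)N}(Cn)^N(3n)^N .
\]
By Lemma~\ref{lem:cert}, $\E\sosn{g_S}\le Cn\,(n/k)^{r-1/2}=Cn\,(n/k)^{d/2-1}$. Substituting into
\eqref{eq:dec} and taking square roots proves \eqref{eq:U} for odd $d$. This completes the proof of
Theorem~\ref{thm:upper}.\hfill$\square$

\end{document}
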